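\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Distributed Minimum Spanning Trees in Optimal Time\\ by Minimum Labeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds the minimum spanning tree of an $n$-vertex, $m$-edge network of diameter $D$ in $O(D+\sqrt n)$ rounds of the CONGEST model. This removes the $\lg^* n$ factor from the 1998 bound of Kutten and Peleg.\footnote{Throughout, $\lg$ is the binary logarithm and $\lg^*$ is the iterated logarithm.} The new bound is tight: for $D\ge n^{1/4}$, no deterministic algorithm is faster by more than a constant factor. A second algorithm has the same round bound and sends only $m\lg^{O(1)}n$ messages. The best earlier round bound with so few messages was larger by a factor of $\lg n$. Two of our steps use forms of minimum labeling, which Liu and Tarjan used to simplify concurrent connected components algorithms.
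\end{abstract}

\section{Introduction}

Having a network compute its own minimum spanning tree (MST) is a central problem of distributed graph algorithms. In the CONGEST model, in which an edge carries $O(\lg n)$ bits per round, its complexity has long been known approximately but not exactly. Kutten and Peleg \cite{KP} obtained a bound of $O(D+\sqrt n\lg^* n)$ rounds, which becomes $O(D+\sqrt{n\lg^* n})$ when their parameter is rebalanced. The standard lower bound is $\Omega(D+\sqrt{n/\lg n})$ \cite{PR,ElkinLB}. Algorithms that send a nearly linear number of messages are slower: the fastest we know of takes $O((D+\sqrt n)\lg n)$ rounds \cite{Elkin}.

The $\lg^* n$ factor is the price of symmetry breaking. The known algorithms grow pieces of the MST by linking trees together, and they coordinate the links so that no tree gets too deep. Liu and Tarjan \cite{LT} showed that in finding connected components on a PRAM one can do without such coordination. Their algorithms do \emph{minimum labeling}: a label is only ever replaced by a smaller one. They let trees become deep, they let trees sit idle, and they move the difficulty into the analysis, one of whose tools is a logarithmic \emph{level} attached to each label.

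We apply uncoordinated linking to the distributed MST problem and determine its deterministic round complexity. Our algorithm \textsf{T} takes $O(D+\sqrt n)$ rounds. It grows trees with no symmetry breaking at all, and afterward cuts them into few short pieces by minimum labeling, in an order chosen to suit the trees. A small sharpening of the known lower bound argument shows that $\Omega(D+\sqrt n)$ rounds are needed if $D\ge n^{1/4}$. Our algorithm \textsf{M} also takes $O(D+\sqrt n)$ rounds, and it sends $m\lg^{O(1)}n$ messages, which is best possible to within a polylogarithmic factor. For this we need a leader election algorithm that is both fast and frugal. We get one by a second use of minimum labeling, analyzed by means of levels.

The rest of the paper has five sections. \S\ref{frame} gives the model, the lower bound, and the known results we use. \S\ref{algs} describes the algorithms and proves them correct. \S\ref{eff} bounds their rounds and messages. \S\ref{rel} compares our work with earlier work, and \S\ref{rem} lists what remains open.

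\section{Algorithmic Framework}\label{frame}

The network is a connected simple graph $G$ with $n$ vertices and $m$ edges. Distances count edges, and $D$ is the diameter. Each vertex has a distinct $b$-bit identifier, where $b=O(\lg n)$; we do not distinguish a vertex from its identifier. Each edge has an integer weight of $O(\lg n)$ bits. We break ties using the ends of the edges, so the MST is unique. Initially a vertex knows only $b$, its identifier, and the weights of its edges. All vertices start together. In each \emph{round}, each vertex can send a message of $O(\lg n)$ bits along each of its edges. At the end each vertex must know which of its edges are in the MST. We assume that $n$ exceeds a suitable constant; otherwise the leader elected in \S\ref{algs} can simply collect the graph.

We begin with the bound we intend to match. The proof uses the graph of Peleg and Rubinovich \cite{PR}. Using all the bits of the weights avoids the logarithmic loss in the usual statement.

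\begin{theorem}\label{lower}
If $n^{1/4}\le D\le n/2$, every deterministic MST algorithm takes $\Omega(D+\sqrt n)$ rounds on some $n$-vertex network of diameter $O(D)$.
\end{theorem}
\begin{proof}
In both constructions below we attach leaves to one vertex to bring the number of vertices to $n$. If $D\ge\sqrt n$, take a cycle of $2D$ vertices. Give one edge $e$ weight $3$, the opposite edge weight $2$ or $4$, and all others weight $1$. The ends of $e$ need $D-1$ rounds to learn whether $e$ is in the MST.

Suppose $D<\sqrt n$. Let $s=\lfloor n^{1/4}/2\rfloor$ and $L=s^2$. Take $L$ disjoint paths, each with one vertex in each of the \emph{columns} $0,1,\dots,L$, and one more path, the \emph{highway}, with vertices in columns $0,s,2s,\dots,L$. All these edges have weight $1$. Join each highway vertex by a \emph{spoke} to each other vertex in its column. The diameter is $O(s)$. The spoke to path $i$ has weight $\alpha_i\in\{2,4,\dots,2L\}$ in column $0$, weight $\beta_i\in\{3,5,\dots,2L+1\}$ in column $L$, and weight $2L+2$ elsewhere. For each $i$ the MST contains just one spoke to path $i$, the lightest.

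Suppose an algorithm always stops within $T\le L/2$ rounds. Let Alice know $\alpha$ and Bob know $\beta$. They simulate the algorithm so that after round $t$ Alice knows the states of columns $0$ to $L-1-t$ and Bob knows those of columns $t+1$ to $L$. For round $t$ Alice lacks at most one message, sent along a highway edge from a column beyond $L-t\ge t$. Bob can supply it. The situation for Bob is symmetric. Thus they exchange $O(T\lg n)$ bits, and Alice learns which spokes in column $0$ are in the MST.

Consider the $L^L$ inputs in which $\beta_i=\alpha_i+1$ for all $i$. In each, all spokes in column $0$ are in the MST. Suppose two of them, $(\alpha,\beta)$ and $(\alpha',\beta')$, produce the same conversation, and say $\alpha'_i>\alpha_i$. Then $(\alpha',\beta)$ produces this conversation too, and Alice answers as she does on $(\alpha',\beta')$. Since $\alpha'_i>\beta_i$, she is wrong. Hence there are at least $L^L$ conversations, and $T=\Omega(L)=\Omega(\sqrt n)$.
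\end{proof}

We use two standard facts about minimum spanning forests. The lightest edge leaving a set of vertices is in the forest, and an edge is in the forest if and only if it is not the heaviest edge on any cycle. If $F$ is part of the MST, we denote by $G/F$ the multigraph formed by contracting each tree of $F$. The rest of the MST is the MST of $G/F$.

Our algorithms communicate over a rooted spanning tree, say of height $h$. If each vertex forwards one waiting item per round, the root can \emph{gather} $q$ items in $O(h+q)$ rounds and at most $qh$ messages. Running the same schedule backward returns a reply to the source of each item. Pipelining lets the root compute $q$ sums over all the vertices in $O(h+q)$ rounds and $O(nq)$ messages.

We need three published results. The first is that a maximal independent set of an oriented cycle with $O(\lg n)$-bit identifiers can be found deterministically in $O(\lg^* n)$ rounds \cite{CV}. The second is the pipeline algorithm of Garay, Kutten, and Peleg, which we call \emph{filtering}.

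\begin{lemma}[\cite{GKP,KP}]\label{filter}
Suppose the vertices of a rooted tree of height $h$ hold a total of $q$ weighted edges of a multigraph with vertex set $\{1,\dots,N\}$. There is a deterministic algorithm by which the root learns the minimum spanning forest of these edges in $O(h+N)$ rounds. Each vertex sends to its parent only a subforest of the edges held by its descendants (itself included), each edge once, and $O(1)$ other messages.
\end{lemma}

Filtering thus takes $O(n+\min\{nN,qh\})$ messages. Within the same bounds the root can \emph{mark} any edges of the forest, by sending them back, one per round, along the paths on which they came.

The third result, needed only for algorithm \textsf{M}, is the construction of sparse covers from the network decomposition of Rozho\v n and Ghaffari \cite{RG}. The message bound appears in \cite{GT}.

\begin{lemma}[\cite{RG,GT}]\label{cover}
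There is an integer $\lambda=\lg^{O(1)}n$ such that, given $n$ and $d\ge1$, a deterministic algorithm constructs the following in $O(d\lambda)$ rounds and $O(m\lambda)$ messages: a family of vertex sets, called \emph{clusters}, with distinct $O(\lg n)$-bit names, and for each cluster a rooted tree in $G$ of height at most $d\lambda$ that contains the cluster. Any two vertices at distance at most $d$ are in a common cluster. Each vertex is in at most $\lambda$ clusters and each edge is in at most $\lambda$ trees. Each vertex knows its clusters, and knows its parent and children in each tree containing it.
\end{lemma}

By increasing $\lambda$ we can assume that $\lambda\ge\lg n$.

\section{Algorithms}\label{algs}

We build our two algorithms out of seven steps:
\begin{itemize}
\item Algorithm \textsf{T}: \emph{elect}; \emph{grow}; \emph{cut}; \emph{name}; \emph{finish}
\item Algorithm \textsf{M}: \emph{elect}; \emph{grow}; \emph{cut}; \emph{name}; \emph{shrink}; \emph{sparsify}; \emph{finish}
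\end{itemize}

The first step elects a root and builds a breadth-first tree. The obvious method is minimum labeling: each vertex repeatedly adopts the smallest identifier it has heard of. This is fast, but a label can change $\Omega(D)$ times. We have each vertex reveal its identifier gradually. For $0\le j\le b$, let $u^{(j)}$ be the string formed from $u$ by replacing every bit after the $j$-th by $1$. As binary numbers, $u^{(0)}\ge u^{(1)}\ge\dots\ge u^{(b)}=u$. The following pseudocode reveals one bit every $\delta$ rounds, maintaining a label $v.\ell$ for each vertex $v$:

\begin{quote}
\emph{flood}$(\delta)$:\\
\hspace*{1em}\textbf{for} each vertex $v$ \textbf{do} $v.\ell=11\cdots1$\\
\hspace*{1em}\textbf{for} round $\tau=1,2,\dots,2b\delta$ and each vertex $v$ \textbf{do}\\
\hspace*{2em}\textbf{if} $v.\ell$ changed in round $\tau-1$ \textbf{then} send $v.\ell$ to all neighbors\\
\hspace*{2em}$v.\ell=$ the minimum of $v.\ell$ and the labels received\\
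\hspace*{2em}\textbf{if} $\tau=j\delta$ for an integer $j\le b$ \textbf{then} $v.\ell=\min\{v.\ell,v^{(j)}\}$

\emph{elect}:\\
\hspace*{1em}\textbf{for} $\delta=1,2,4,\dots$ \textbf{do} \{\emph{flood}$(\delta)$; \emph{test}$(\delta)$\} \textbf{until} a test succeeds
\end{quote}

In \emph{test}$(\delta)$, each vertex $u$ with $u.\ell=u$ grows a breadth-first tree, to depth at most $b\delta$, through vertices labeled $u$. These trees are disjoint. Each vertex tells its neighbors which tree it is in, if any, and each tree reports to its root whether any edge leaves it. A tree that no edge leaves is a breadth-first spanning tree of $G$. If there is such a tree the test succeeds, and its root, which we henceforth call \emph{the root}, announces this before the next iteration is due.

The root then computes $n$ and the height $h$ of its tree, and broadcasts $n$ and
\[ k=\min\{n,\ h+\lceil\sqrt n\rceil\}. \]
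We have $h\le k$, $n/k\le k$, and $k=O(D+\sqrt n)$. Every later step will take $O(k)$ rounds, so the vertices can stay synchronized by fixed deadlines.

The second step builds a subforest $F$ of the MST, initially without edges. In phase $i$ we call a tree of $F$ \emph{active} if it has fewer than $2^{i+1}$ vertices and \emph{passive} otherwise.

\begin{quote}
\emph{grow}:\\
\hspace*{1em}\textbf{for} $i=0,1,2,\dots$ \textbf{while} $2^i<k$ \textbf{do}\\
\hspace*{2em}\textbf{for} each active tree, concurrently, \textbf{do}\\
\hspace*{3em}label all its vertices with its minimum vertex\\
\hspace*{3em}add to $F$ the lightest edge leaving it, if there is one
\end{quote}

The links are uncoordinated, so a phase can create a tree of enormous depth. Such a tree is passive, and its vertices need no labels until \emph{grow} is over.

\begin{lemma}\label{growlem}
After \emph{grow}, $F$ is part of the MST and each of its trees has at least $k$ vertices.
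\end{lemma}
\begin{proof}
Each added edge is the lightest one leaving some set. Suppose each tree has at least $2^i$ vertices before phase $i$. An active tree either spans $G$, and so has $n\ge k$ vertices, or is linked to another tree. Thus after phase $i$ each tree has at least $2^{i+1}$ vertices or spans $G$. The lemma follows by induction.
\end{proof}

Now we must label the trees, deep as they are. We do this by cutting them into $O(n/k)$ pieces of length $O(k)$, few enough that the root can hear from them all.

Replace each edge of $F$ by two opposite \emph{arcs}. Each vertex orders its neighbors in $F$ cyclically, and the successor of arc $(v,w)$ is $(w,z)$, where $z$ follows $v$ in the order at $w$. This makes the arcs of each tree into a cycle, its \emph{tour}, which has at least $2(k-1)\ge k$ arcs. Each arc is simulated by its tail and identified by its pair of ends. In $O(1)$ rounds every arc can exchange messages with its successor and its predecessor. Each vertex chooses one of its outgoing arcs as its \emph{home}. A vertex \emph{belongs} to an interval of a tour if its home is in the interval. An interval is simulated by its first arc, whose identifier it takes and whose tail is its \emph{head}.

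The following pseudocode partitions the tours into intervals called \emph{segments}. The parameter $g$ is a power of two no greater than $k/8$.

\begin{quote}
\emph{segment}$(g)$:\\
\hspace*{1em}make each arc a segment\\
\hspace*{1em}\textbf{for} $\gamma=1,2,4,\dots$ \textbf{while} $\gamma<g$ \textbf{do}\\
\hspace*{2em}find a maximal independent set of each cycle of segments\\
\hspace*{2em}append each segment not in the set to the nearest preceding one in the set\\
\hspace*{2em}split each segment of $4\gamma$ or more arcs into two nearly equal halves
\end{quote}

The final segments have between $g$ and $2g$ arcs, but finding them takes $O(g\lg^* n)$ rounds, so we cannot afford to make $g$ proportional to $k$. We stop short by a factor of $\lg^* n$ and go the rest of the way by minimum labeling.

Let $K=\lg^* n$. Suppose the segments are colored so that any $K+1$ consecutive ones have distinct colors. Given an order on the colors, the \emph{label} of a segment is the segment of minimum color among itself and the next $K-1$. A \emph{block} is a maximal run of consecutive segments with the same label. A bad order can make every segment a separate block. But we can use so few colors that there is time to try every order.

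\begin{quote}
\emph{cut}:\\
\hspace*{1em}\emph{segment}$(g)$, where $g$ is the largest power of two no greater than $k/(8K)$\\
\hspace*{1em}color the segments as in Lemma~\ref{color} below\\
\hspace*{1em}\textbf{for} each order on the colors \textbf{do} count the blocks in all the tours\\
\hspace*{1em}form the blocks for an order that gives the fewest

\emph{name}:\\
\hspace*{1em}gather from each block its identifier and that of the next block on its tour\\
\hspace*{1em}at the root, reconstruct the tours and number them $1,\dots,N$\\
\hspace*{1em}return to each block the number of its tour\\
\hspace*{1em}pass the number along the block, and from each vertex to its neighbors
\end{quote}

Now each vertex knows the number of its own tree and of the tree of each neighbor, and $N\le n/k$. The last step computes the MST of $G/F$ from a set of \emph{candidate} edges, each held by its smaller end. In algorithm \textsf{T} every edge between different trees is a candidate.

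\begin{quote}
\emph{finish}:\\
\hspace*{1em}filter the candidates, as edges of $G/F$\\
\hspace*{1em}mark the edges of the resulting forest and add them to $F$
\end{quote}

Filtering all the edges can take $\Omega(n^{3/2})$ messages even in a sparse graph. Algorithm \textsf{M} first reduces the number of candidates to $(n/k)\lg^{O(1)}n$. Since $h$ can be proportional to $k$, it can consult the root only $O(1)$ times, so it does most of the reduction in clusters of smaller radius. The clusters overlap, and to make room for the resulting congestion the algorithm begins by reducing the number of trees. Let $x=\lambda^2$.

\begin{quote}
\emph{shrink}:\\
\hspace*{1em}\textbf{for} each block \textbf{do}\\
\hspace*{2em}\textbf{for} each other tree \textbf{do} find the lightest edge to it from a vertex of the block\\
\hspace*{2em}select the $x$ lightest of these edges, or all of them if there are fewer\\
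\hspace*{1em}filter the selected edges, giving the root a forest $S$\\
\hspace*{1em}at the root, make each tree of $F$ a \emph{group}\\
\hspace*{1em}\textbf{while} there are two or more groups and some group $Z$ has at most $x$ trees \textbf{do}\\
\hspace*{2em}choose the lightest edge of $S$ leaving $Z$, and merge the two groups it joins\\
\hspace*{1em}mark the chosen edges and add them to $F$\\
\hspace*{1em}number the groups $1,\dots,N'$ and distribute the numbers as in \emph{name}
\end{quote}

\begin{lemma}\label{shrinklem}
Step \emph{shrink} adds only MST edges to $F$, and $N'\le\max\{1,N/x\}$.
\end{lemma}
\begin{proof}
Let $Z$ be a group of at most $x$ trees that is not the only group, and let $e$ be the lightest edge of $G$ leaving $Z$. Consider the block to which the end of $e$ in $Z$ belongs. Any lighter edge from a vertex of this block stays inside $Z$. Such edges reach at most $x-1$ other trees, none of which contains the far end of $e$. Hence the block selects $e$. Since $e$ is in the MST it is in $S$, and it is the edge chosen for $Z$. When the loop stops, either there is one group or every group has more than $x$ trees.
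\end{proof}

We do not change the tours when \emph{shrink} enlarges $F$. Let $\rho$ be the largest power of two no greater than $k/\lambda^3$. Given segments and clusters, call a segment a \emph{member} of cluster $C$ if its head is in $C$. Let $G_C$ be the submultigraph of $G/F$ consisting of the edges both of whose ends belong to members of $C$.

\begin{quote}
\emph{sparsify}:\\
\hspace*{1em}\emph{segment}$(\rho)$\\
\hspace*{1em}construct the clusters of Lemma~\ref{cover} with $d=4\rho$\\
\hspace*{1em}\textbf{for} each cluster $C$, concurrently, \textbf{do}\\
\hspace*{2em}find the minimum spanning forest of $G_C$ and make its edges candidates
\end{quote}

We postpone to \S\ref{eff} the details of how the steps communicate.

\begin{theorem}\label{correct}
Algorithms \textsf{T} and \textsf{M} compute the MST.
\end{theorem}
\begin{proof}
Step \emph{elect} stops only with a breadth-first spanning tree, and we show in Theorem~\ref{electthm} that it does stop. By Lemmas~\ref{growlem} and \ref{shrinklem}, $F$ is part of the MST when \emph{finish} begins. It suffices to show that each edge $e$ of the MST of $G/F$ is then a candidate. For \textsf{T} this is immediate. In \textsf{M} each segment has fewer than $2\rho$ arcs (Lemma~\ref{seglem}), so the heads of the segments to which the ends of $e$ belong are at distance at most $4\rho$. They lie in a common cluster $C$, so $e$ is in $G_C$. Since $e$ is not the heaviest edge on any cycle of $G/F$, it is in the minimum spanning forest of $G_C$.
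\end{proof}

\section{Efficiency}\label{eff}

We analyze \emph{elect} first, then the rest of \textsf{T}, and then the two extra steps of \textsf{M}.

\subsection{Analysis of \emph{elect}}

An induction on $\tau$ shows that after round $\tau$ of \emph{flood}$(\delta)$,
\begin{equation}\label{label}
v.\ell=\min\{u^{(j)} : j\delta+\mathrm{dist}(u,v)\le\tau\}.
\end{equation}
We define the \emph{level} of a label to be the position of its last $0$, counting from the left, or zero if it has no $0$. Levels can fall as well as rise, but they rise slowly.

\begin{lemma}\label{levels}
During \emph{flood}$(\delta)$ the label of a vertex changes at most $4b$ times.
\end{lemma}
\begin{proof}
Suppose $v.\ell$ changes from $y$ to $z<y$ in round $\tau$. Let $j$ and $i$ be the levels of $y$ and $z$, respectively. Then $i\ge1$. By (\ref{label}), $z=u^{(i')}$ for some $u$ and $i'$ such that $i'\delta+\mathrm{dist}(u,v)\le\tau$. We have $i\le i'$ and $z=u^{(i)}$. By (\ref{label}) again, for each $t<i$ the label of $v$ is at most $u^{(t)}$ after round $\tau-(i-t)\delta$.

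Taking $t=i-1$ gives $u^{(i)}<y\le u^{(i-1)}$. Thus $y$ agrees with $u$ in its first $i-1$ bits and has a $1$ in position $i$. In particular $j\ne i$: every change of label changes the level.

Suppose $j<i$. Then $y=u^{(j)}$. Taking $t=j$ shows that the label is at most $y$ after round $\tau-(i-j)\delta$. Labels never increase, so it equals $y$ from then until round $\tau$. Thus a rise of $i-j$ in level comes at least $(i-j)\delta$ rounds after the preceding change, or after the start if there is none.

Since there are $2b\delta$ rounds, the rises total at most $2b$. The level starts at zero and is never negative, so the falls also total at most $2b$.
\end{proof}

\begin{theorem}\label{electthm}
Step \emph{elect} takes $O(D+\lg n)$ rounds and $O(m\lg^2 n)$ messages.
\end{theorem}
\begin{proof}
If $b\delta\ge D$, then by (\ref{label}) \emph{flood}$(\delta)$ labels every vertex with the minimum vertex, and the test succeeds. An iteration takes $O(b\delta)$ rounds, which sums to $O(D+b)$ over the $O(\lg n)$ iterations. Each flood sends at most $8bm$ messages by Lemma~\ref{levels}, and each test sends $O(m)$.
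\end{proof}

\subsection{Analysis of \textsf{T}}

\begin{lemma}\label{growtime}
Step \emph{grow} takes $O(k)$ rounds and $O(m\lg n)$ messages.
\end{lemma}
\begin{proof}
Phase $i$ begins with a \emph{sweep} of $2^{i+1}$ rounds. Once a vertex $v$ has heard from all its neighbors in $F$ other than $w$, it sends to its neighbor $w$ the number of vertices on its side of $\{v,w\}$ and the minimum of these vertices. A vertex that hears from all its neighbors in $F$ learns the size and the minimum vertex of its tree. In an active tree every vertex does so in time. A vertex that does not, or that learns a size of at least $2^{i+1}$, knows that its tree is passive.

Next, the vertices of active trees send their labels to their neighbors. An edge leaves an active tree if and only if its other end sent a different label or none. A second sweep finds the lightest such edge, and its end in the tree informs its other end. The phase takes $O(2^i)$ rounds and $O(m)$ messages, and we sum over $i<\lg k$.
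\end{proof}

\begin{lemma}\label{seglem}
Procedure \emph{segment}$(g)$ takes $O(g\lg^* n)$ rounds and $O(n\lg^2 n)$ messages. Each final segment has at least $g$ and fewer than $2g$ arcs.
\end{lemma}
\begin{proof}
Suppose that at the start of iteration $\gamma$ all lengths are in $[\gamma,2\gamma)$, as is true initially. Since $g\le k/8$, each tour has at least eight segments. Consecutive members of a maximal independent set are separated by one or two segments, so appending gives lengths in $[2\gamma,6\gamma)$ and splitting gives lengths in $[2\gamma,4\gamma)$. One round on the cycles of segments takes $O(\gamma)$ actual rounds and $O(n)$ messages, and the iteration needs $O(\lg^* n)$ such rounds. Summing over $\gamma$ gives the bounds.
\end{proof}

In \emph{cut} we have $k/(16K)<g\le k/(8K)$, so the call of \emph{segment} takes $O(k)$ rounds. There are at most $2n/g$ segments, and each tour has more than $4K$ of them. Call two distinct segments \emph{close} if they are at most $K$ positions apart on a tour. By shifting $K$ times in each direction, every segment can learn one word from each segment close to it in $O(gK)=O(k)$ rounds and $O(nK)$ messages. We call this an \emph{exchange}.

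\begin{lemma}\label{color}
Three exchanges suffice to give close segments distinct colors, using $Q$ colors, where $Q!=O(\lg n)$.
\end{lemma}
\begin{proof}
We start with the identifiers as colors and apply Linial's color reduction \cite{Linial} three times. Suppose the colors are $t$-bit strings. Fix a prime $p$ with $2Kt<p\le4Kt$, and view the bits of a color as the coefficients of a polynomial modulo $p$. Two distinct such polynomials agree at fewer than $t$ points, and at most $2K$ segments are close to a given one. Hence after one exchange each segment can find a point at which its polynomial differs from those of all the segments close to it. Its new color is the pair consisting of this point and the value of its polynomial there. Close segments get distinct new colors, and there are $p^2=O(K^2t^2)$ possible colors.

Initially $t=O(\lg n)$. After one reduction $t=O(\lg\lg n)$, and after two $t=O(\lg\lg\lg n)$. The third gives $Q=O((\lg^* n\,\lg\lg\lg n)^2)$. Thus $\lg Q!\le Q\lg Q=o(\lg\lg n)$.
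\end{proof}

\begin{lemma}\label{blocks}
Step \emph{cut} takes $O(k)$ rounds and $O(n\lg^2 n)$ messages. It produces $O(n/k)$ blocks, each with fewer than $k$ arcs.
\end{lemma}
\begin{proof}
A given segment can be the label of at most $K$ segments. Thus a block has fewer than $2gK<k$ arcs, no block is an entire tour, and the number of blocks equals the number of segments whose label differs from that of the preceding segment.

Let $s_0,s_1,\dots,s_K$ be consecutive segments. Their colors are distinct. The labels of $s_0$ and $s_1$ differ exactly when the minimum of these colors is that of $s_0$ or $s_K$. This happens for a fraction $2/(K+1)$ of the orders. Averaged over all orders, the number of blocks is therefore at most
\[ \frac{2n}{g}\cdot\frac{2}{K+1}<\frac{64\,n}{k}, \]
and the best order does at least as well as the average.

After one exchange of colors, each segment knows for every order whether it begins a block. The root obtains the $Q!$ counts as sums in $O(h+Q!)$ rounds and $O(nQ!)$ messages, and it broadcasts the index of the best order. Lemmas~\ref{seglem} and \ref{color} account for the rest of the step.
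\end{proof}

\begin{theorem}\label{thmT}
Algorithm \textsf{T} takes $O(D+\sqrt n)$ rounds and $O(m\lg^2 n+n^{3/2})$ messages.
\end{theorem}
\begin{proof}
Theorem~\ref{electthm} and Lemmas~\ref{growtime} and \ref{blocks} cover the first three steps. Step \emph{name} gathers $O(n/k)$ items and passes one word along each block and across each edge. This takes $O(h+n/k+k)=O(k)$ rounds and $O(hn/k+m)=O(m)$ messages. Since $N\le n/k\le\sqrt n$, Lemma~\ref{filter} implies that \emph{finish} takes $O(k)$ rounds and $O(n^{3/2})$ messages.
\end{proof}

\subsection{Analysis of \textsf{M}}

Since $k\ge\sqrt n$, any fixed power of $\lambda$ is $O(k)$, and $1\le\rho\le k/8$ for large $n$.

\begin{lemma}\label{shrinktime}
Step \emph{shrink} takes $O(k)$ rounds and $O(m+n\lambda^2)$ messages.
\end{lemma}
\begin{proof}
Each block selects its edges by a pipeline. An arc considers the edges it receives from its predecessor in the block, together with the edges from its tail to other trees if it is the home of its tail. It repeatedly passes on the lightest of these whose far tree differs from those of the edges it has already passed on, stopping after $x$ edges or when none is left. An edge that the block should select is never dropped, because no lighter edge from the block has the same far tree and lighter edges reach fewer than $x$ trees. By induction the input to an arc is sorted and has distinct far trees, so its $j$-th output depends only on its own edges and its first $j$ inputs. Hence the $i$-th arc can send its $j$-th output at time $i+j$.

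The last arc sends its list back along the block, which tells the ends of the selected edges. All this takes $O(k+x)$ rounds and $O(nx)$ messages. There are $O(xn/k)$ selected edges, so filtering and marking take $O(h+N)$ rounds and $O(n+hxn/k)=O(nx)$ messages. Distributing the new numbers costs the same as \emph{name}.
\end{proof}

\begin{lemma}\label{sparsetime}
Step \emph{sparsify} takes $O(k)$ rounds and $O(m\lambda^3)$ messages. It produces $O(n\lambda^4/k)$ candidates.
\end{lemma}
\begin{proof}
Forming the segments and clusters takes $O(\rho\lambda)$ rounds and $O(m\lambda^2)$ messages. There are at most $2n/\rho$ segments, each a member of at most $\lambda$ clusters, so there are at most $2n\lambda/\rho=O(n\lambda^4/k)$ memberships. All the vertices that belong to a segment are in one tree of $F$. Thus the forest of $G_C$ has no more edges than $C$ has members, which gives the bound on candidates.

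We can simulate one \emph{tick}, in which each edge of each cluster tree carries a message, by $\lambda$ rounds. Let $H=4\rho\lambda$, a bound on the heights of these trees. By one broadcast in each tree, taking $H$ ticks and $O(m\lambda)$ messages in all, each vertex learns its depth in each tree that contains it.

Each cluster $C$ runs Bor\r uvka's algorithm on $G_C$. Each member holds the label in $\{1,\dots,N'\}$ of its current component of $G_C$, initially the number of its tree in $F$. A phase has three parts.
\begin{enumerate}
\item[(i)] Each segment passes its at most $\lambda$ pairs (cluster, label) to the vertices that belong to it, and they send the pairs to their neighbors. A pass in the opposite direction finds, for each of these clusters $C$, the lightest edge of $G_C$ from the segment to another component. This takes $O(\rho+\lambda)$ rounds and $O(m\lambda)$ messages.
\item[(ii)] Each member submits to the tree of $C$ its label and its lightest edge, with the label of the far end, or a dummy edge of infinite weight if it has none. At tick $H-t+j$, a vertex at depth $t$ sends to its parent the lightest edge it has for label $j$, and sends nothing if it has none. Its children did the same one tick earlier. Thus after $H+N'$ ticks the root of the tree of $C$ knows the lightest edge leaving each component.
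\item[(iii)] This vertex merges the components along these edges and gives each new component the minimum of its old labels. Reversing the schedule of (ii), it sends to all members with label $j$ their new label and the edge chosen for $j$. The members pass the chosen edges along their segments, and the ends of these edges record them as candidates.
\end{enumerate}
Each membership causes at most $2H$ messages in the cluster trees, for a total of $O(n\lambda^2)$. A phase therefore takes $O(\lambda(H+N'))$ rounds and $O(m\lambda+n\lambda^2)$ messages.

A phase at least halves the number of components that have a leaving edge, so $\lambda\ge\lg n$ phases suffice. The messages total $O(m\lambda^3)$. The rounds total $O(\rho\lambda^3+\lambda^2N')$, which is $O(k)$ since $\rho\lambda^3\le k$ and, by Lemma~\ref{shrinklem}, $\lambda^2N'\le\max\{\lambda^2,N\}$.
\end{proof}

\begin{theorem}\label{thmM}
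Algorithm \textsf{M} takes $O(D+\sqrt n)$ rounds and $m\lg^{O(1)}n$ messages.
\end{theorem}
\begin{proof}
As in the proof of Theorem~\ref{thmT}, the first four steps take $O(k)$ rounds and $O(m\lg^2n)$ messages. Lemmas~\ref{shrinktime} and \ref{sparsetime} cover the next two. By Lemmas~\ref{filter} and \ref{sparsetime}, \emph{finish} takes $O(k)$ rounds and $O(n+hn\lambda^4/k)=O(n\lambda^4)$ messages.
\end{proof}

\section{Related Work}\label{rel}

Work on the distributed MST problem has pursued first messages, then rounds, and then both. The algorithm of Gallager, Humblet, and Spira \cite{GHS} takes $O(n\lg n)$ rounds and $O(m+n\lg n)$ messages. Garay, Kutten, and Peleg \cite{GKP} obtained the first round bound sublinear in $n$ for networks of small diameter. They introduced the two-stage plan that we follow: grow trees until there are few, and then filter. Kutten and Peleg \cite{KP} improved the first stage and obtained $O(D+\sqrt n\lg^* n)$ rounds, with $O(m+n^{3/2})$ messages once a root is given. Their first stage keeps the trees shallow by repeated use of deterministic coin tossing. We also use coin tossing, in \emph{segment}, but only at scales so small that its cost does not matter. Algorithm \textsf{T} is their algorithm with a new first stage.

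Peleg and Rubinovich \cite{PR} proved a lower bound of $\Omega(\sqrt n/\lg n)$ rounds. Elkin \cite{ElkinLB} and Das Sarma et al.\ \cite{DasSarma} improved it and extended it to approximation algorithms and to other problems. Kor, Korman, and Peleg \cite{KKP} used a deterministic fooling argument with large weights for MST verification. Theorem~\ref{lower} is a routine combination of these techniques, and we claim no new method for it.

In our model $\Omega(m)$ messages are necessary \cite{KPPRT}. Pandurangan, Robinson, and Scquizzato \cite{PRS} were the first to come within polylogarithmic factors of both lower bounds at once. Their algorithm is randomized, and our use of sparse covers to save messages follows theirs. Elkin \cite{Elkin} gave a deterministic algorithm that takes $O((D+\sqrt n)\lg n)$ rounds and $O(m\lg n+n\lg n\lg^* n)$ messages. Haeupler, Hershkowitz, and Wajc \cite{HHW} gave a general framework for results of this kind. Algorithm \textsf{M} is faster than all of these, although it sends more messages than Elkin's algorithm by a polylogarithmic factor. Selecting several light edges at once, as in \emph{shrink}, is an idea used by Lotker et al.\ \cite{Lotker}. A separate line of work, recently advanced by Izumi, Kitamura, and Masuzawa \cite{IKM}, assumes that vertices initially know their neighbors and trades rounds for fewer than $m$ messages.

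From Liu and Tarjan \cite{LT} we take minimum labeling as a substitute for symmetry breaking and the tolerance of deep trees. Our levels resemble theirs, which they trace to the analysis of path halving. Their level is the logarithm of the gap between a vertex and its parent. Ours is $b$ minus the logarithm of the length of the longest range of identifiers that a label can stand for. Letting large trees wait is also part of the PRAM algorithms of Johnson and Metaxas \cite{JM} and Chong and Lam \cite{CL}. Minima of sliding windows, and the density $2/(K+1)$ in Lemma~\ref{blocks}, are familiar in string processing under the names \emph{winnowing} \cite{SWA} and \emph{minimizers} \cite{Roberts}. Fixing a random choice by summing over a spanning tree is a known way to derandomize distributed algorithms \cite{CPS}. What matters here is that one such summation suffices.

Peleg \cite{Peleg} showed how to elect a leader in $O(D)$ rounds with $O(mD)$ messages. Kutten et al.\ \cite{KPPRT} gave a deterministic algorithm that takes $O(D\lg n)$ rounds and $O(m\lg n)$ messages. Neither is good enough for Theorem~\ref{thmM}. Casteigts et al.\ \cite{CMRZ} spread identifiers bit by bit, with corrections, in order to use messages of constant size. Procedure \emph{flood} is similar in spirit, but it slows the release of bits in order to bound the number of corrections.

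\section{Remarks}\label{rem}

Theorems~\ref{lower} and \ref{thmT} show that the deterministic round complexity of the MST problem in the CONGEST model is $\Theta(D+\sqrt n)$ for $D\ge n^{1/4}$. Theorem~\ref{thmM} shows that this speed is compatible with a nearly optimal number of messages.

Our upper bounds hold for all $D$, but our lower bound does not. For very small diameters faster algorithms are known, and we have not tried to determine the exact complexity below $n^{1/4}$. The lower bound is also restricted to deterministic algorithms, since a randomized protocol can compare two weights by exchanging far fewer than $\lg n$ bits. We do not know whether randomization can save a factor of up to $\sqrt{\lg n}$.

We have made no effort to optimize the power of $\lg n$ in Theorem~\ref{thmM}, which comes mainly from Lemma~\ref{cover}. It is open whether $O(D+\sqrt n)$ rounds and $O(m+n\lg n)$ messages can be achieved together. We also do not know whether the bound of $O(m\lg^2 n)$ messages in Theorem~\ref{electthm} can be improved without losing speed.

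Finally, we have assumed synchronous rounds. Lemma~\ref{levels} depends on timing in an essential way, and it would be interesting to know what can be done without a clock.

\end{document}
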